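\documentclass[12pt,reqno]{amsart}
\usepackage{amsfonts, amsmath, amssymb, enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\def\bfx{{\mathbf x}}
\def\dbA{{\mathbb A}} \def\dbF{{\mathbb F}} \def\dbK{{\mathbb K}} \def\dbP{{\mathbb P}}
\def\calB{{\mathcal B}} \def\calC{{\mathcal C}} \def\calD{{\mathcal D}}
\def\calE{{\mathcal E}} \def\calG{{\mathcal G}} \def\calN{{\mathcal N}}
\def\calO{{\mathcal O}} \def\calX{{\mathcal X}} \def\grM{{\mathfrak M}}
\def\del{{\delta}} \def\tet{{\theta}} \def\lam{{\lambda}} \def\eps{\varepsilon}
\def\le{\leqslant} \def\ge{\geqslant}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title[Diophantine inequalities]{Diophantine inequalities over function fields
in more than $2d$ variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

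\begin{abstract}
Let $F$ be a non-singular form of degree $d$ in $s$ variables over
$\dbF_q((1/t))$. Spencer and Wooley showed that $F$ takes arbitrarily small
values at non-zero polynomial arguments when $s>d^2$. We show that, in the
absence of local obstructions, the condition $s>2d$ suffices when the
characteristic is large in terms of $d$. The condition $s\ge 3d$ suffices in
every characteristic exceeding $d$, provided that $q$ is large. In the same
ranges we prove that isotropic irrational forms take a dense set of values, and
that rational forms satisfy the Hasse principle. These conclusions follow from
asymptotic formulae for which the bound $s>2d$ is best possible.
\end{abstract}
\maketitle

\section{Introduction}
The Oppenheim conjecture, proved by Margulis \cite{Mar}, asserts that an
irrational indefinite quadratic form of rank at least three takes arbitrarily
small values at non-zero integral points. For real forms of higher degree, the
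general theorem of Schmidt \cite{Sch} needs odd degree and a very large number
of variables. Over function fields, Spencer and Wooley \cite[Theorem 1.1]{SW}
showed that $d^2+1$ variables suffice for every form of degree $d$. Since there
are anisotropic forms in $d^2$ variables, any further progress must take account
of local solubility. Our purpose is to show that $2d+1$ variables then suffice,
provided that the characteristic is large.

We first fix some notation. Let $\dbF_q$ have characteristic $p$, and put
$\dbK=\dbF_q(t)$ and $\dbK_\infty=\dbF_q((1/t))$. We write
$\langle\cdot\rangle$ for the absolute value on $\dbK_\infty$ with
$\langle t\rangle=q$, and also for the maximum norm on vectors. Throughout, $F$
is a form of degree $d\ge 3$ in $s$ variables. Its {\it rank} $\rk F$ is the
codimension of the affine variety $\nabla F=0$, so that $F$ is non-singular when
$\rk F=s$. A form over $\dbK_\infty$ is {\it irrational} when it is not a scalar
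multiple of a form over $\dbK$. Given a large number $q_0$, we consider the
hypothesis that either
\begin{equation}\label{1.1}
\rk F>2d\ \text{ and }\ p\ge q_0,\qquad\text{or}\qquad
\rk F\ge 3d,\ \ p>d\ \text{ and }\ q\ge q_0.
\end{equation}

\begin{theorem}\label{t1.1}
There is a number $q_0=q_0(d)$ with the following property. Let
$F\in\dbK_\infty[\bfx]$ be non-singular and satisfy \eqref{1.1}. Then the
inequality $\langle F(\bfx)\rangle<\eps$ has a non-zero solution
$\bfx\in\dbF_q[t]^s$ for every $\eps>0$ if and only if either
\begin{enumerate}[(a)]
\item $F$ is irrational and has a non-trivial zero over $\dbK_\infty$, or
\item $F$ is a multiple of a form over $\dbK$ having a non-trivial zero over
every completion of $\dbK$.
\end{enumerate}
\end{theorem}

For irrational forms we may allow singularities, and approximate an arbitrary
target with a power saving.

\begin{theorem}\label{t1.2}
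There are positive numbers $q_0=q_0(d)$ and $\nu=\nu(d)$ with the following
property. Let $F\in\dbK_\infty[\bfx]$ be an irrational form satisfying
\eqref{1.1} and having a non-singular zero over $\dbK_\infty$. Then for each
$\xi\in\dbK_\infty$, the inequality
$$\langle F(\bfx)-\xi\rangle<\langle\bfx\rangle^{-\nu}$$
has infinitely many solutions $\bfx\in\dbF_q[t]^s$. In particular, the set
$F(\dbF_q[t]^s)$ is dense in $\dbK_\infty$.
\end{theorem}

The quadratic Oppenheim conjecture in odd characteristic is due to Mohammadi
\cite{Moh}. In higher degree, Spencer \cite{Spe} treats diagonal forms in
$(4/3+o(1))d\log d$ variables, with no need for $q$ to be large. We know of no
earlier result for general irrational forms in at most $d^2$ variables. Note
also that the small values supplied by \cite{SW} may all be zero, so that the
density assertion does not follow from that work even when $s>d^2$.

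Both theorems are consequences of the following asymptotic formulae.

\begin{theorem}\label{t1.3}
There are positive numbers $q_0$ and $\nu$, depending only on $s$ and $d$, such
that the following holds for every non-singular form $F$ satisfying \eqref{1.1}.
\begin{enumerate}[(a)]
\item Suppose that $F$ is irrational, and fix $\xi\in\dbK_\infty$. Then for an
infinite sequence of natural numbers $e$, and all integers $M$ with
$0\le M\le\nu e$, one has
$$\#\{\bfx\in\dbF_q[t]^s:\langle\bfx\rangle<q^e,\
\langle F(\bfx)-\xi\rangle<q^{-M}\}=q^{(s-d)e-M}\bigl(c_F+O(q^{-\nu e})\bigr).$$
Here $c_F>0$ when $F$ has a non-trivial zero over $\dbK_\infty$. The sequence
contains all large integers when two coefficients $\lam_1,\lam_2$ of $F$ satisfy
$\langle a_1\lam_1+a_2\lam_2\rangle\gg\langle{\mathbf a}\rangle^{-2}$ for
non-zero ${\mathbf a}\in\dbF_q[t]^2$.
\item Suppose that $F\in\dbK[\bfx]$. Then as $e\to\infty$ one has
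$$\#\{\bfx\in\dbF_q[t]^s:\langle\bfx\rangle<q^e,\ F(\bfx)=0\}
=q^{(s-d)e}\bigl(c_F+O(q^{-\nu e})\bigr).$$
Here $c_F>0$ when $F$ has a non-trivial zero over every completion of $\dbK$.
\end{enumerate}
\end{theorem}

Part (b) is an analogue of Birch's theorem. It was proved by Lee \cite{Lee} with
a number of variables exponential in $d$, and recently by Hase-Liu \cite{HL} for
$s>2d(d-1)$, when $p>d$ and $q$ is large. For Fermat forms of degree $d\ge 5$ in
large characteristic, Sawin \cite{Saw} requires $s\ge 4d-5$. For cubic forms in
characteristic exceeding $5$, the Hasse principle itself is known for $s\ge 6$
by work of Tian \cite{Tia}.

The condition $s>2d$ in Theorem \ref{t1.3} is sharp. Indeed, the form
$\sum_{i=1}^d\lam_i(x_i^d-y_i^d)$ has at least $q^{de}$ zeros in the box, and
this is incompatible with (a) when $M$ is large. We do not know whether the
conclusion of Theorem \ref{t1.2} persists for $d<\rk F\le 2d$. Moreover, in
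contrast with \cite{SW}, our method says nothing for small $q$, and our
estimates are not uniform in $F$.

Following Pugin \cite{Pug}, Sawin \cite{Saw} and Hase-Liu \cite{HL}, we obtain
cancellation in the circle method from the dimension of a singular locus. These
authors bound one exponential sum at a time. We sum instead over large affine
subspaces of frequencies, so that only singular points lying on the variety of
solutions are relevant. In \S\ref{s3} we bound the exceptional rational curves
of a fixed degree on a hypersurface. In \S\ref{s4} we transfer these bounds to
unbounded degree, and to coefficients in $\dbK_\infty$. The circle method is
applied in \S\ref{s5}, and the theorems are deduced in \S\ref{s6}. The geometric
input for the second alternative in \eqref{1.1} is supplied in \S\ref{s7}.

Henceforth we suppose that $s>2d$, and write
$$r=s-d,\qquad D=d-1,\qquad \kappa=1/(4s).$$
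We fix a positive number $\del$ sufficiently small in terms of $s$ and $d$.

\section{Cones and point counting}\label{s2}
In this section we assemble some tools. A {\it cone} is a non-empty closed
subset of an affine space stable under scalar multiplication. Each homogeneous
equation lowers the dimension of a cone by at most one. A cone of dimension at
most $a$ meets a general linear subspace of codimension $a$ only at $0$. A
linear map whose kernel meets a cone only at $0$ is finite on that cone.
Finally, given a cone over an algebraically closed valued field, the reductions
of its integral points form a cone of the same dimension over the residue field
(see \cite[\S\S2.4 and 3.2]{MS}).

\begin{lemma}\label{l2.1}
Let $g_1,\ldots,g_l$ be vectors of forms, each homogeneous of positive degree,
that are linearly independent at every non-zero point of a cone $\Gamma$. If a
fixed non-zero vector lies in their span at every such point, then
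$\dim\Gamma\le 1$.
\end{lemma}

\begin{proof}
The coefficients expressing this vector are regular functions on
$\Gamma\setminus\{0\}$, homogeneous of negative degree. They are therefore
sections of negative line bundles on $\dbP\Gamma$, and so vanish on any
component of positive dimension.
\end{proof}

Let $\psi$ be a non-trivial additive character of the finite field $\dbF_Q$.

\begin{lemma}\label{l2.2}
Let $f=(f_1,\ldots,f_l)$ be forms of degree $d$ in $m$ variables over $\dbF_Q$.
Let $\Sigma$ be the cone on which $f=0$ and the $\nabla f_i$ are linearly
dependent, and suppose that $\dim\Sigma\le\sigma\le m-l-5$. Then for each
$a\in\dbF_Q^l$ and each non-zero linear form $\lam$, the quantities
$$\#\{x\in\dbF_Q^m:f(x)=a\}-Q^{m-l}\qquad\text{and}\qquad
\sum_{f(x)=a}\psi(\lam(x))$$
are both $O_{m,d}(Q^{(m-l+\sigma+3)/2})$.
\end{lemma}

\begin{proof}
The theorem of Hooley and Katz \cite{Hoo} (see also \cite[Theorem 6.1]{GL})
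states that a projective complete intersection of dimension $n$, with singular
locus of dimension at most $u$, has $\#\dbP^n(\dbF_Q)+O(Q^{(n+u+1)/2})$ points.
The implied constant depends only on the degrees and the ambient dimension. The
systems $f(x)=ax_0^d$ and $f(x)=0$ define complete intersections, with
$(n,u)=(m-l,\sigma)$ and $(m-l-1,\sigma-1)$ respectively. On subtracting, we
find that the first quantity is $O(Q^{(m-l+\sigma+1)/2})$.

Let $\Sigma'$ be the analogue of $\Sigma$ for the restriction of $f$ to
$\ker\lam$. At each point of $\Sigma'\setminus\Sigma$, the form $\lam$ lies in
the span of the $\nabla f_i$. By applying Lemma \ref{l2.1} to a general linear
section of $\Sigma'$ of codimension $\dim\Sigma$, we see that
$\dim\Sigma'\le\sigma+1$. The previous argument now shows that each hyperplane
$\lam(x)=b$ contains $Q^{m-l-1}+O(Q^{(m-l+\sigma+1)/2})$ solutions, and the
second estimate follows.
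\end{proof}

We shall also use the following theorem of Bombieri \cite{Bom}.

\begin{lemma}\label{l2.3}
The zeta function of a variety defined in $\dbA^m$ over $\dbF_q$ by $l$
equations of degree at most $d$ has at most $(4d+9)^{m+l}$ zeros and poles,
counted with multiplicity.
\end{lemma}

\section{Rational curves on hypersurfaces}\label{s3}
In this section $F$ is a non-singular form over an algebraically closed field
$k$, and $X\subset\dbA^s$ is the cone $F=0$. We write $V_L$ for the space of
polynomials in one variable of degree less than $L$, and put
$$X_L=\{y\in V_L^s:F(y(z))=0\}.$$
Fix a monomial occurring in $F$, and let $\calG$ be the space of forms of degree
$d$ that omit it. To each $y\in V_L^s$ we attach the three linear maps
\begin{equation}\label{3.1}
v\mapsto v\wedge\nabla F(y),\qquad \omega\mapsto\omega\wedge\nabla F(y),\qquad
G\mapsto G(y).
\end{equation}
Here $v\in k[z]^s$ has degree at most $(D-\del)L$, the bivector
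$\omega\in\bigwedge^2k[z]^s$ has degree at most $(D-1+\kappa)L$, and
$G\in\calG$. Let $\calB_L$ be the cone of those $y\in X_L$ for which one of
these maps is not injective.

\begin{theorem}\label{t3.1}
Put $\beta=\del/(2d)$. There is a natural number $C=C(s,d)$ such that
$$\dim X_L\le rL+C\qquad\text{and}\qquad\dim\calB_L\le(r-\beta)L+C$$
whenever the characteristic is zero, or is sufficiently large in terms of $s$,
$d$ and $L$. When $s\ge 3d$, the same holds in every characteristic exceeding
$d$.
\end{theorem}

We defer the last assertion to \S\ref{s7}. The others rest on the next lemma.
The idea of playing the normal bundle of a subvariety against the gradient of
$F$ is used by Yu \cite{Yu} to bound families of lines, following Beheshti and
Riedl \cite{BR}. We need a statement about adjoint divisors, since these control
curves of all degrees, as in \cite{LT}.

\begin{lemma}\label{l3.2}
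Suppose that $k$ has characteristic zero. Let $Y\subsetneq\dbP X$ be an
irreducible closed subvariety of positive dimension. Let $K$ and $H$ be the
canonical and hyperplane classes on a resolution $\widetilde Y$ of $Y$. Then
$K+(r-1)H$ is effective.
\end{lemma}

\begin{proof}
Suppose otherwise. Write $\dim Y=m-1$ and $H^j(l)=H^j(\widetilde Y,K+lH)$, so
that $H^0(l)=0$ for $l\le r-1$. Since $H$ is big and nef, the Kawamata-Viehweg
theorem \cite[Theorem 4.3.1]{Laz} gives $H^j(l)=0$ for $j,l\ge 1$. The
polynomial $\chi(K+lH)$, of degree $m-1$, thus vanishes for $1\le l\le r-1$.
Hence $m\ge r$, and the number $c=s-m$ satisfies $c\le d\le r-1$.

We claim that
\begin{equation}\label{3.2}
H^j(l)=0\qquad(j\le r-2,\ l\le r-1).
\end{equation}
This is already known for $l\ge 1$. The Koszul complex of the coordinates
$x_1,\ldots,x_s$ is exact on $\widetilde Y$. It shows that $H^j(l)=0$ provided
that $H^{j-i}(l+1+i)=0$ for $0\le i\le j$. When $l\le 0$ and $j\le r-2$ one has
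$l+1+i\le r-1$, and so \eqref{3.2} follows by descending induction on $l$.

Since $\nabla F$ has no zero on $\widetilde Y$, the complex with terms
$$\calC^i={\textstyle\bigwedge^i}(k^s)^*\otimes\calO\bigl(K+(m-(c-i)D)H\bigr)$$
and differential $\nabla F\wedge(\cdot)$ is also exact. The kernel of
$\calC^c\to\calC^{c+1}$ is therefore resolved by $\calC^{c-1},\ldots,\calC^0$.
But $m\le s-2$, so that $m-D\le r-1$, and \eqref{3.2} gives
$H^j(\calC^{c-1-j})=0$ for $0\le j<c$. This kernel consequently has no non-zero
global section.

On the other hand, the expression $x\wedge dx\wedge\cdots\wedge dx$, with $m-1$
factors $dx$, is a non-zero section of
$\bigwedge^mk^s\otimes\calO(K+mH)\cong\calC^c$. Under this isomorphism, the
differential corresponds to contraction with $\nabla F$. Since
$\nabla F\cdot x=0$ and $\nabla F\cdot dx=0$ on the cone over $Y$, the section
lies in the kernel. This is a contradiction.
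\end{proof}

\begin{proof}[Proof of the first assertion of Theorem \ref{t3.1}]
For fixed $s,d,L,C$, the assertion is a first order statement about
algebraically closed fields. We may therefore suppose that the characteristic is
zero. Write each non-zero $y\in X_L$ as $hy'$, where $h$ is monic, and $y'$ has
coprime coordinates of maximal degree $l$. The choice of $h$ contributes at most
$L-1-l$ dimensions.

An irreducible family of vectors $y'$, with $l\ge 1$, sweeps out a subvariety
$Y$ of $\dbP X$. Its general member lifts to a free curve $\gamma$ on
$\widetilde Y$ (see \cite[II.3.10]{Kol}), so that the family has dimension at
most $-K\cdot\gamma+s$. Also, effective divisors have non-negative degree on
$\gamma$. The dimension is thus at most $rl+s$ when $Y=\dbP X$, and by Lemma
\ref{l3.2} it is at most $(r-1)l+s$ otherwise. These bounds are trivial for
$l=0$. Hence $\dim X_L\le rL+s$, and for every form $G$ not divisible by $F$ one
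has
\begin{equation}\label{3.3}
\dim\{y\in X_L:G(y)=0\}\le(r-1)L+s.
\end{equation}
On letting $G$ vary in $\calG$, we dispose of the third map in \eqref{3.1}.

The vectors $y$ with $l\le(1-\del/D)L$ form a set of dimension at most
$$\max_l\,(rl+s+L-l)\le(r-\del)L+s.$$
This disposes of the first map, for $\nabla F(y')$ has coprime coordinates and
degree $Dl$, and any $v$ in the kernel is a polynomial multiple of it.

It remains to treat the second map when $l>(1-\del/D)L$. Put
$j=\lfloor(\kappa+\del)L\rfloor+1$, and consider an irreducible family $T$ of
the relevant vectors $y'$, all congruent modulo $z^j$. Let $\dot y$ be tangent
to $T$ at $y'$, and let $\omega\ne 0$ lie in the kernel. Since
$\dot y\cdot\nabla F(y')=0$, contraction of the relation
$\omega\wedge\nabla F(y')=0$ shows that $\iota_{\dot y}\omega=f\nabla F(y')$ for
some polynomial $f$. This polynomial is divisible by $z^j$, whilst
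$$\deg f\le(D-1+\kappa)L-(D-1)l<j.$$
Thus $\iota_{\dot y}\omega=0$. For general $z_0$, all vectors $\dot y(z_0)$
therefore lie in a subspace of dimension $s-2$. By generic smoothness, the
evaluation map $\dbA^1\times T\to\dbA^1\times X$ is not dominant.

It follows that $P(z,y'(z))=0$ on $T$, for some non-zero polynomial $P(z,x)$
whose coefficients as a polynomial in $z$ lie in a graded complement of the
ideal $(F)$. Replace $T$ by its asymptotic cone, and then by the limit of this
cone under $y(z)\mapsto y(\lam z)$ as $\lam\to 0$. Both operations preserve
dimension. The first replaces $P$ by its part of highest degree in $x$, and the
second extracts the coefficient of the lowest power of $z$. Hence \eqref{3.3}
gives $\dim T\le(r-1)(l+1)+s$. Allowing for $h$ and for the residue class modulo
$z^j$, we obtain a set of dimension at most
$(r-1)L+s+sj\le(r-\frac12)L+2s$. This completes the proof.
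\end{proof}

\section{The critical locus}\label{s4}
We now put $k=\overline{\dbF}_q$ and $\tau=1/t$, and suppose that
$F\in\dbF_q[[\tau]][\bfx]$ is non-singular over $\dbK_\infty$. We make no
assumption on its reduction. Fix $L=\lceil C\del^{-9}\rceil$. When $q_0$ is
large, the hypothesis \eqref{1.1} ensures that Theorem \ref{t3.1} holds for this
value of $L$. Regard $V_e$ as a space of polynomials in $\tau$, and consider the
cone
$$\calX(e)=\{x\in V_e^s:F(x)\equiv 0\ ({\rm mod}\ \tau^{d(e-1)})\}.$$

We study $\calX(e)$ by means of its points over the completed algebraic closure
$\Omega$ of $k((\rho))$. Write $\|\cdot\|$ for the supremum of the absolute
values of the coefficients of a vector of power series over $\Omega$. By the
{\it zeros} of a non-zero bounded vector $f$ we mean those of a general
$k$-linear combination of its coordinates. By Weierstrass preparation, the
number of zeros of $f=\sum f_lz^l$ with $|z|\le R$ is the largest index
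maximising $\|f_l\|R^l$, and the number with $|z|<R$ is the least such index. In
particular:
\begin{equation}\label{4.1}
\parbox{0.85\textwidth}{if $\|f\|\le 1$ and $f$ has at least $Z$ zeros in the
disc $|\tau|\le|\rho|$, then $|f|\le|\rho|^Z$ on this disc, and the reduction of
$f$ vanishes to order at least $Z$ at $\tau=0$.}
\end{equation}

\begin{lemma}\label{l4.1}
One has $\dim\calX(e)\le(r+\del^9)e+O(1)$ for all $e\ge 1$.

Suppose further that $e$ is large, and that $S\subseteq\calX(e)$ is a cone of
dimension at least $re-a$, where $0\le a\le\del^3e$. Take $e'\equiv e\pmod L$
with $\del^3e\le e'<\del^3e+L$. Then there is a cone $S'\subseteq\calX(e')$, of
dimension at least $re'-a-\del^9e$, with the following property. For each $x'$
in a dense subset of $S'$, there is a point $x\in S(\Omega)$, with $\|x\|=1$ and
with reduction $\tau^{e-e'}x'$, such that
\begin{enumerate}[(i)]
\item every non-zero bounded bivector $\omega$ with $\omega\wedge\nabla F(x)=0$
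has at least $(D-1+\kappa/2)e$ zeros on the circle $|\tau|=|\rho|$;
\item every non-zero $v\in V_{N-e}^s(\Omega)$ with
$v\wedge\nabla F(x)\equiv 0\pmod{\tau^N}$, for some $N>e$, has at least
$(D-d\del)e$ zeros on this circle;
\item no $G\in\calG$ with coefficients in $k[[\tau]]$, one of them a unit,
satisfies $G(x)\equiv 0\pmod{\tau^{de-e'}}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Apply Theorem \ref{t3.1} over the algebraic closure of $k((\tau))$. Put
$$u_1=\lfloor(r-\beta)L\rfloor+C\qquad\text{and}\qquad
u_2=rL+C-u_1\ge\beta L.$$
Since $k$ is infinite, there are a subspace $U\subset V_L^s$ of codimension
$u_1$ and a linear map $\pi:U\to\dbA^{u_2}$, both defined over $k$, with
$U\cap\calB_L=\{0\}$ and $\ker\pi\cap X_L=\{0\}$. Choose distinct
$\zeta_1,\zeta_2,\ldots\in k^\times$ and put $\tau_i=\zeta_i\rho$. Given a form
$G$ over $k[[\tau]]$, write $G_i$ for its specialisation at $\tau=\tau_i$. By
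the Nullstellensatz, there is a natural number $c=c(F)$ such that
\begin{equation}\label{4.2}
\parbox{0.85\textwidth}{if $y\in U(\Omega)$, $\|y\|=1$ and
$\|F_i(y)\|<|\rho|^c$, then $\|\pi y\|\ge|\rho|^c$, and each map $A$ in
\eqref{3.1}, formed with $F_i$, satisfies $\|Af\|\ge|\rho|^c\|f\|$ for all $f$.}
\end{equation}
For the last assertion one applies the Nullstellensatz to the coefficients of
$F(y)$ together with the maximal minors of $A$, and then uses Cramer's rule. We
put $J=(d+3)c$.

We next introduce coordinates by means of partial fractions. Suppose that
$e=nL+e'$ with $e'\ge 3LJ$. Put $g=\prod_{i=1}^n(\tau-\tau_i)^L$ and
$z_i=(\tau-\tau_i)/\rho^{2J+1}$. Each $x\in V_e^s(\Omega)$ is uniquely of the
shape
$$x=g\Bigl(y_0+\rho^{-J}\sum_{i=1}^nz_i^{-L}y_i(z_i)\Bigr),\qquad
y_0\in V_{e'}^s,\quad y_1,\ldots,y_n\in V_L^s.$$
Write $B=\max_{0\le i\le n}\|y_i\|$, and let $\|\cdot\|_i$ be the supremum norm
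on the disc $|z_i|\le 1$. On this disc one has $|z_l|=|\rho|^{-2J}$ for
$l\ne i$, and the function $\phi_i=\rho^{-J}gz_i^{-L}$ has constant absolute
value, which is at least $|\rho|^{nL+2JL}$. Hence
\begin{equation}\label{4.3}
\|x-gy_0\|\le|\rho|^JB\qquad\text{and}\qquad\|x/\phi_i-y_i\|_i\le|\rho|^JB.
\end{equation}
Let $G$ be a form of degree $d$ over $k[[\tau]]$ for which
$G(x)\equiv 0\pmod{\tau^{dnL+(2dL+1)J}}$. Since $\|G(x)\|\le B^d$, we have
$\|G(x/\phi_i)\|_i\le|\rho|^JB^d$. The coefficients of $G$ and $G_i$ differ by
at most $|\rho|^{2J+1}$ on our disc, and so
\begin{equation}\label{4.4}
\|G_i(y_i)\|\le|\rho|^JB^d\qquad(1\le i\le n).
\end{equation}
This applies in particular to $G=F$ when $x\in\calX(e)$.

Let $S\subseteq\calX(e)$ be any cone, and let $S_1\subseteq S(\Omega)$ be
defined by the conditions $y_1,\ldots,y_n\in U$. By \eqref{4.2} and \eqref{4.4},
the linear map $\Pi x=(y_0,\pi y_1,\ldots,\pi y_n)$ satisfies
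$\|\Pi x\|\ge|\rho|^cB$ on $S_1$. Thus $\Pi$ is finite on $S_1$, and the
reduction of $\Pi S_1$ has an irreducible component $T$ with
$\dim T\ge\dim S-nu_1$. In particular, one has $\dim S\le se'+n(rL+C)$. The
first assertion of the lemma follows on taking $e'=O(1)$.

Now take $S$ and $e'$ as in the second assertion, so that
\begin{equation}\label{4.5}
\dim T\ge re'+nu_2-a-Cn.
\end{equation}
The closure $S'$ of the projection of $T$ to $V_{e'}^s$ has the required
dimension. Call an index $i\ge 1$ {\it good} when the coordinate $\pi y_i$ does
not vanish identically on $T$. If $n_0$ indices are not good, then
$\dim T\le se'+(n-n_0)u_2$. Thus \eqref{4.5} gives
$n_0\beta L\le de'+a+Cn\ll\del^3e$, and there are at least $(1-\del)e/L$ good
indices.

Take a general point of $T$, with first coordinate $x'\ne 0$, and choose
$x\in S_1$ so that $\Pi x$ is integral and reduces to this point. Then
$B\le|\rho|^{-c}$. By \eqref{4.3}, the vector $x$ has norm $1$ and reduction
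$\tau^{nL}x'$, whence $x'\in\calX(e')$. For good $i$ we have $\|y_i\|\ge 1$. Let
$\hat y_i$ be a scalar multiple of $y_i$ of norm $1$. Then \eqref{4.4} gives
$\|F_i(\hat y_i)\|\le|\rho|^{3c}$, so that \eqref{4.2} applies to $\hat y_i$. A
form $G$ violating (iii) would likewise satisfy
$\|G_i(\hat y_i)\|\le|\rho|^{3c}$ and $\|G_i\|=1$, contrary to \eqref{4.2}. This
proves (iii).

The discs $\calD_i=\{|\tau-\tau_i|<|\rho|\}=\{|z_i|<|\rho|^{-2J}\}$ are disjoint
subsets of the circle $|\tau|=|\rho|$. Suppose that $i$ is good, and that the
bivector $\omega$ in (i) has $l\le(D-1+\kappa)L$ zeros in $\calD_i$. Normalise
so that $\|\omega\|_i=1$. The terms of degree exceeding $l$ in the expansion of
$\omega$ in powers of $z_i$ have norm at most $|\rho|^{2J}$. On discarding them,
we obtain a polynomial $\omega'$ of norm $1$ which, by \eqref{4.3}, satisfies
$$\|\omega'\wedge\nabla F_i(\hat y_i)\|\le|\rho|^{J-c}.$$
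This contradicts \eqref{4.2}. Summing over the good indices, we obtain (i).

In (ii), normalise so that $\|v\|=1$, and put $\omega=v\wedge\nabla F(x)$. By
(i), either $\omega=0$, or $\omega$ has at least
\begin{equation}\label{4.6}
Z=N+(D-1+\kappa/2)e
\end{equation}
zeros with $|\tau|\le|\rho|$. Hence $\|\omega\|_i\le|\rho|^Z$. Suppose that $i$
is good, and that $v$ has at most $(D-\del)L$ zeros in $\calD_i$. The supremum
of $|v|$ for $|\tau|\le|\rho|$ is at least $|\rho|^{N-e}$, and so
$\|v\|_i\ge|\rho|^{N-e+2JDL}$. Consequently, when $e$ is large,
$$\|v\wedge\nabla F(x/\phi_i)\|_i\le|\rho|^{\kappa e/2-4JDL}\|v\|_i
\le|\rho|^J\|v\|_i.$$
On truncating $v$ as before, we again contradict \eqref{4.2}. Summing over the
good indices, we obtain (ii).
\end{proof}

When $F$ is irrational, we select our scales in the manner of Davenport and
Heilbronn \cite{DH}. Fix non-zero coefficients $\lam_1,\lam_2$ of $F$ with
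$\lam_1/\lam_2\notin\dbK$, and put $H=\lfloor\kappa e/10\rfloor$. We call $e$
{\it admissible} when the congruence
\begin{equation}\label{4.7}
a_1\lam_1+a_2\lam_2\equiv 0\pmod{\tau^{4H}}
\end{equation}
has no non-zero solution in $V_{H+1}^2$. By linearity, it is immaterial whether
we work over $\dbF_q$ or $k$.

There are infinitely many admissible $e$. For when $H$ is large, solutions for
$H$ and $H+1$ are proportional, their determinant having degree at most $2H+1$
and vanishing to order at least $4H-O(1)$. If solutions existed for all large
$H$, a single coprime pair would therefore satisfy \eqref{4.7} modulo
$\tau^{3H}$ for all such $H$, which is impossible. Under the Diophantine
hypothesis of Theorem \ref{t1.3}(a), every large $e$ is admissible, as one sees
on multiplying \eqref{4.7} by $t^H$.

We now treat two cases together, always with $e$ large in terms of $F$.
\begin{enumerate}[(I)]
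\item The form $F$ is irrational, $e$ is admissible, and
$d(e-1)<N\le(d+\del^9)e$. Here we consider only the place $\tau=0$, and all
divisors are supported there.
\item The coefficients of $F$ are polynomials in $\tau$ of maximal degree $c_0$,
and $N=d(e-1)+c_0+1$. Here we consider all places of $\dbP^1$, and identify
$V_l$ with $H^0(\dbP^1,\calO(l-1))$.
\end{enumerate}
Let $\Phi:V_e^s\to V_N$ send $x$ to $F(x)$ modulo $\tau^N$, and let $\Theta$ be
the dual of $V_N$. For an effective divisor $h$, let $\Theta[h]$ be the
annihilator of the elements of $V_N$ vanishing on $h$, so that
$\dim\Theta[h]\le\deg h$. Write $\dv x$ for the greatest common divisor of the
coordinates of $x$. By the Nullstellensatz, there is an effective divisor
$\Delta=\sum c_\varpi\varpi$, supported at the places of bad reduction of $F$,
such that
\begin{equation}\label{4.8}
\val_\varpi\nabla F(x)\le D\val_\varpi x+c_\varpi
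\end{equation}
for all non-zero local vectors $x$. We say that $\tet\in\Theta$ is
{\it critical at $x$} when $\tet\circ d\Phi_x=0$.

\begin{theorem}\label{t4.2}
There is a cone $\calE\subseteq V_e^s$, with
$\dim(\calE\cap\Phi^{-1}(0))\le(r-\del^7)e$, such that whenever $\tet$ is
critical at a point $x\notin\calE$, one has $\tet\in\Theta[D\dv x+\Delta]$.
\end{theorem}

\begin{proof}
We begin with case (I). Let $\calE$ be the cone of those $x$ for which
$v\wedge\nabla F(x)\equiv 0\pmod{\tau^N}$ has a non-zero solution
$v\in V_{N-e}^s$. Write $\tet(f)$ as the coefficient of $\tau^{N-1}$ in
$\vartheta f$, with $\vartheta\in V_N$. Then $\tet$ is critical at $x$ precisely
when
\begin{equation}\label{4.9}
\vartheta\nabla F(x)\equiv v\pmod{\tau^N}\quad\text{for some }v\in V_{N-e}^s.
\end{equation}
When $x\notin\calE$ this forces $v=0$, and the desired conclusion follows from
\eqref{4.8}.

Suppose that $S=\calE\cap\Phi^{-1}(0)$ has dimension exceeding $(r-\del^7)e$,
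and apply Lemma \ref{l4.1} with $a=\del^7e$. For each pair $x',x$ that it
supplies, take $v$ as in the definition of $\calE$, with $\|v\|=1$. By (ii) and
\eqref{4.1}, its reduction is $\tau^bv'$, where $v'$ is a non-zero polynomial
vector and $(D-d\del)e\le b<N-e$. The reduction of $v\wedge\nabla F(x)$ is
$\tau^{b+D(e-e')}v'\wedge\nabla F(x')$, and this vanishes to order at least $Z$,
with $Z$ as in \eqref{4.6}. Hence
$$\deg v'\le(d+1)\del e\qquad\text{and}\qquad
v'\wedge\nabla F(x')\equiv 0\pmod{\tau^{5H}}.$$

Consider the equations $v'\wedge\nabla G(x')=0$, taken for all these $x'$, as a
linear system over $k((\tau))$ in an unknown form $G$ of degree $d$. Its entries
are polynomials of degree at most $(d+2)\del e$. Since $\del$ is small, all its
minors have degree at most $H$, and so the non-zero ones have valuation at most
$H$. By Cramer's rule, the system has an exact solution $F^*$ with
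$F^*\equiv F\pmod{\tau^{4H}}$. If the solution space were a line, it would be
spanned by a form with coefficients in $V_{H+1}$. Two of these coefficients
would yield a non-zero solution of \eqref{4.7}, contrary to admissibility.

There is therefore a solution $G\in\calG$ with coefficients in $k[[\tau]]$, one
of them a unit. The vectors $\nabla F^*(x')$ and $\nabla G(x')$ are both
multiples of $v'$, and so Euler's identity gives
$$G(x')\nabla F^*(x')=F^*(x')\nabla G(x').$$
Here $\val F^*(x')\ge d(e'-1)$ and $\val\nabla G(x')\ge D\val x'$, whilst
\eqref{4.8} gives $\val\nabla F^*(x')\le D\val x'+O(1)$. Thus
$\val G(x')\ge de'-O(1)$ on a dense subset of $S'$, and hence on all of
$S'(\Omega)$. But $\dim S'\ge(r-\del^3)e'$, and so this contradicts part (iii)
of Lemma \ref{l4.1}, applied now to $S'$.

In case (II), let $\calE$ be the cone of those $x$ for which
$\omega\wedge\nabla F(x)=0$ has a non-zero polynomial solution $\omega$ of
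degree less than $N-2e$. Since $N-2e=(D-1)e+O(1)$, the dimension bound is
immediate from part (i) of Lemma \ref{l4.1}. Suppose that $\tet$ is critical at
$x\notin\calE$. Write $\nabla F(x)=h\phi$ with $h=\dv\nabla F(x)$, and put
$N'=N-\deg h$. Then $\phi$ has coprime coordinates of maximal degree $N'-e$.
Represent the functional $f\mapsto\tet(hf)$ on $V_{N'}$ by $\vartheta$. As in
\eqref{4.9}, we have $\vartheta\phi\equiv v\pmod{\tau^{N'}}$ with
$\deg v<N'-e$. The bivector $\tau^{-N'}v\wedge\phi$ is a polynomial of degree
less than $N-2e$, and so it vanishes. Thus $v$ is a polynomial multiple of
$\phi$, whence $v=0$ and $\vartheta=0$. We conclude that $\tet\in\Theta[h]$, and
\eqref{4.8} completes the proof.
\end{proof}

\section{Solving inequalities via the circle method}\label{s5}
We remain in one of the cases (I) and (II). Put
$$n=se-N,\qquad w=\lfloor\del^7e/4\rfloor,\qquad j=\lfloor w/(4s)\rfloor.$$
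The {\it major arcs} are the points of the cone
$\grM=\bigcup_{\deg h=j}\Theta[h]$, which has dimension at most $2j$. Fix
$\eta\in V_N(\dbF_q)$. For each power $Q$ of $q$, let $\calN(Q)$ be the number
of $x\in V_e^s(\dbF_Q)$ with $\Phi(x)=\eta$, and write
$$S(\tet)=\sum_{x\in V_e^s(\dbF_Q)}\psi\bigl(\tet(\Phi(x)-\eta)\bigr),\qquad
E(Q)=\calN(Q)-Q^{-N}\sum_{\tet\in\grM(\dbF_Q)}S(\tet).$$

\begin{theorem}\label{t5.1}
When $q$ is large in terms of $s$ and $d$, one has $|E(q)|\le q^{n-\del^8e}$.
\end{theorem}

\begin{proof}
We first fix $e$ and estimate $E(Q)$ as $Q\to\infty$. Implied constants in these
estimates may depend on anything other than $Q$ and the subspace $W$ chosen
below. The letter $\Lambda$ denotes a quantity, varying from line to line, that
is at most $\del^9e$ times a constant depending only on $s$ and $d$. Thus
$|n-re|\le\Lambda$.

For $0\le b<e$, consider the pairs $(\tet,x)$ in which $\tet\ne 0$ is critical
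at $x\notin\calE$, and $\deg\dv x=b$. Let $Z_b^0$ be the set of such pairs with
$\Phi(x)=0$, and $Z_b^1$ the set of the others. The divisor $\dv x$ has at most
$b$ parameters. By Theorem \ref{t4.2}, the functional $\tet$ then has at most
$Db+O(1)$ parameters. The quotient of $x$ by its divisor lies in $V_{e-b}^s$,
and indeed in $\calX(e-b)$ when $\Phi(x)=0$. Hence the functionals that occur
form a set of dimension at most $db+\Lambda$. Also, since $r\ge d+1$, Lemma
\ref{l4.1} gives
$$\dim Z_b^0\le db+r(e-b)+\Lambda\le n-b+\Lambda,\qquad
\dim Z_b^1\le se-rb+\Lambda.$$
By Euler's identity, all these pairs satisfy $\tet(\Phi(x))=0$.

Let $W\subset\Theta$ be a general subspace of codimension $w$, and let
$W^\perp\subset V_N$ be its annihilator. For fixed non-zero $\tet$ and $f$ with
$\tet(f)=0$, the conditions $\tet\in W$ and $f\in W^\perp$ have codimensions $w$
and $N-w$ in the Grassmannian, and together they have codimension $N-1$. The
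subset $Z_b^1(W)$ of $Z_b^1$ on which $\Phi(x)\in W^\perp$ therefore satisfies
$$\dim Z_b^1(W)\le n+w-rb+\Lambda.$$
Pairs in $Z_b^0\cup Z_b^1(W)$ with $\tet\in W$ occur only when $db+\Lambda>w$,
and they then form a set of dimension at most
$$\max\{n-b-w,\ n-rb\}+\Lambda\le n-w-w/d+\Lambda.$$
Furthermore, it follows from Theorem \ref{t4.2} that
$\calE\cap\Phi^{-1}(W^\perp)$ has dimension at most $n-3w+\Lambda$.
Consequently, both this last cone and the cone $\Sigma$ of Lemma \ref{l2.2},
for the $N-w$ forms obtained by composing $\Phi$ with a basis of $W$, have
dimension at most
$$\sigma_0=n-w-w/d+\Lambda.$$
Finally, since $4j\le w$, no two distinct points of $\grM$ are congruent modulo
$W$. All these properties hold on a dense open subset of the Grassmannian. For
every large $Q$ we may therefore choose $W$ to be defined over $\dbF_Q$.

By orthogonality, one has
$$\calN(Q)=Q^{-w}\sum_{\tet\in(\Theta/W)(\dbF_Q)}T(\tet),\qquad\text{where}\quad
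T(\tet)=\sum_{\Phi(x)-\eta\in W^\perp}\psi\bigl(\tet(\Phi(x)-\eta)\bigr).$$
Call the coset $\tet+W$ {\it major} when it meets $\grM$ over $k$, and otherwise
{\it minor}. The point of intersection is unique, and hence defined over
$\dbF_Q$. The major cosets are thus indexed by $\grM(\dbF_Q)$.

When $\tet\in\grM(\dbF_Q)$, the summand in $T(\tet)$ depends only on the
restriction of $x$ to a divisor of degree $j$. Its Fourier expansion therefore
involves at most $Q^{sj}$ characters $\psi(\lam(x))$. The coefficients have
modulus at most $1$, and the constant term is $Q^{-se}S(\tet)$. Lemma \ref{l2.2}
now gives
$$Q^{-w}T(\tet)=Q^{-N}S(\tet)+O\bigl(Q^{sj-w+(n+w+\sigma_0+3)/2}\bigr).$$
There are $O(Q^{2j})$ major cosets, and so the errors total
$O(Q^{n-w/2+\Lambda})$.

Suppose next that $\tet+W$ is minor. We apply Lemma \ref{l2.2} to the forms
arising from $W+k\tet$, and sum over the values of $\tet(\Phi(x))$. The main
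terms cancel, and we obtain
\begin{equation}\label{5.1}
T(\tet)\ll Q^{(n+w+\max\{\sigma_0,\sigma\})/2+\Lambda}.
\end{equation}
Here $\sigma$ is the largest dimension of a fibre over $\tet+W$ of one of the
maps $Z\to\Theta/W$, with $Z=Z_b^0$ or $Z=Z_b^1(W)$. As the coset is minor,
Theorem \ref{t4.2} shows that such a fibre is empty unless $Db+\deg\Delta>j$, in
which case $b\ge j/d$. In particular, the hypothesis of Lemma \ref{l2.2} is
satisfied.

The cosets with $\sigma\le\sigma_0$ contribute $O(Q^{n-w/(2d)+\Lambda})$ to
$\calN(Q)$. For the others, fix $Z$ and $\sigma$, and suppose that the cosets
having fibre dimension $\sigma$ form a set of dimension $a$. This set is
constructible, of complexity bounded independently of $W$, and so has $O(Q^a)$
points over $\dbF_Q$. Moreover $a+\sigma\le\dim Z$. On using the bound $a\le w$
when $Z=Z_b^0$, and the bound $a\le db+\Lambda$ when $Z=Z_b^1(W)$, we find in
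both cases that
$$2a+\sigma\le n+w-b+\Lambda.$$
By \eqref{5.1}, these cosets contribute
$$\ll Q^{a-w+(n+w+\sigma)/2+\Lambda}\ll Q^{n-b/2+\Lambda}
\ll Q^{n-j/(2d)+\Lambda}.$$
Since $\del$ is small, we have shown that for all large powers $Q$ of $q$,
\begin{equation}\label{5.2}
E(Q)\ll Q^{n-2\del^8e}.
\end{equation}

It remains to return to the field $\dbF_q$. Let $B_l(Q)$ be the number of pairs
$(h,x)$ over $\dbF_Q$ in which $h$ is an effective divisor of degree $l$ on
which $\Phi(x)-\eta$ vanishes. Divisors of degree at most $2j$ impose
independent conditions on $V_N$. Each $\tet\in\grM$ therefore has a
{\it conductor}, namely the least $h$ with $\tet\in\Theta[h]$. Also, there are
$1+Q+\ldots+Q^l$ effective divisors of degree $l$ on $\dbP^1$. It follows that
$$Q^{-N}\sum_{\tet\in\grM(\dbF_Q)}S(\tet)=
\begin{cases}Q^{j-N}B_j(Q),&\text{in case (I),}\\
Q^{j-N}(B_j(Q)-B_{j-1}(Q)),&\text{in case (II).}\end{cases}$$
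But $B_l(Q)$ counts the points of at most $l+1$ affine varieties of the shape
$hf=\Phi(x)-\eta$, with $h$ monic of given degree. Each involves $O_{s,d}(e)$
variables and equations, of degree at most $d$. By Lemma \ref{l2.3}, we may thus
write $E(q^m)=\sum_\alpha c_\alpha\alpha^m$ for all $m\ge 1$, with distinct
complex numbers $\alpha$ and non-zero integers $c_\alpha$, where
$\sum|c_\alpha|\le A^e$ for some $A=A(s,d)$. On considering the poles of
$\sum_mE(q^m)z^m$, we deduce from \eqref{5.2} that every $\alpha$ satisfies
$|\alpha|\le q^{n-2\del^8e}$. Hence $|E(q)|\le A^eq^{n-2\del^8e}$, and the
theorem follows whenever $q^{\del^8}\ge A$.
\end{proof}

\section{Local densities}\label{s6}
We now evaluate the contribution of the major arcs, and deduce the theorems of
the introduction. Let $\varpi$ be a place with valuation ring $\calO_\varpi$ and
residue field of order $q_\varpi$. For an additive character $\chi$ of
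$\calO_\varpi$ of conductor $\varpi^l$, we claim that
\begin{equation}\label{6.1}
\Bigl|\int_{\calO_\varpi^s}\chi(F(x))\,dx\Bigr|\le A_\varpi q_\varpi^{-ls/d},
\end{equation}
where $A_\varpi$ is independent of $\chi$, and $A_\varpi=D^s$ at places of good
reduction.

To see this, write $x=\varpi^iy$ with $y$ primitive. When
$l-di\ge 2c_\varpi+2$, translation of $y$ by
$\varpi^{l-di-c_\varpi-1}\calO_\varpi^s$ shows, by \eqref{4.8}, that these $x$
contribute nothing. The measure of the remaining set yields \eqref{6.1}, except
when the reduction is good and $l=di+1$. In that case the integral over
$\varpi^i\calO_\varpi^s$ has modulus at most $D^sq_\varpi^{-si-s/2}$, by
Deligne's bound \cite[Th\'eor\`eme 8.4]{Del} for the exponential sum of a
non-singular form. This confirms the claim.

Suppose that $\eta\equiv 0\pmod{\tau^j}$ in case (I), and that $\eta=0$ in case
(II). When $\tet\in\grM(\dbF_q)$ has conductor $h$, the quantity
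$q^{-se}S(\tet)$ is a product of integrals \eqref{6.1}. There are at most
$q^{\deg h}$ such $\tet$. Since $s\ge 2d+1$, the series
$$\sum_hq^{(1-s/d+1/(2d))\deg h}\prod_{\varpi\mid h}A_\varpi$$
converges. We may therefore complete the sum over $h$ with an error
$O(q^{-j/(2d)})$, and Theorem \ref{t5.1} gives
\begin{equation}\label{6.2}
\calN(q)=q^{se-N}\Bigl(\prod_\varpi\mu_\varpi+O(q^{-\del^8e})\Bigr),
\end{equation}
where
$$\mu_\varpi=\lim_{l\to\infty}q_\varpi^{-l(s-1)}
\#\{x\ ({\rm mod}\ \varpi^l):F(x)\equiv 0\ ({\rm mod}\ \varpi^l)\}.$$
The product converges absolutely, and in case (I) it has only one factor. By
Hensel's lemma, one has $\mu_\varpi>0$ when $F$ has a non-trivial zero at
$\varpi$.

\begin{proof}[Proof of Theorem \ref{t1.3}]
Rescale $F$ so that it has the shape required in \S\ref{s4}. In part (a) we do
so by a non-negative power of $\tau$, which increases $M$ by a constant. The
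substitution $x=\tau^{e-1}\bfx$ identifies the box $\langle\bfx\rangle<q^e$ with
$V_e^s(\dbF_q)$. Part (b) is then case (II) of \eqref{6.2}. The inequality in
part (a) becomes
$$F(x)\equiv\tau^{d(e-1)}\xi\pmod{\tau^N},\qquad N=d(e-1)+M+1.$$
Thus (a) is case (I) of \eqref{6.2}, with $e$ running through the admissible
integers. We may take $\nu=\del^{10}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t1.1}]
If $F$ has no non-trivial zero over $\dbK_\infty$, then by compactness one has
$\langle F(\bfx)\rangle\gg\langle\bfx\rangle^d$. If $F$ is a multiple of a form
over $\dbK$, then its values are discrete, so that small values are zeros. The
conditions are therefore necessary. Their sufficiency follows from
\cite[Theorem 1.1]{SW} when $s>d^2$, and from Theorem \ref{t1.3} for the
finitely many remaining values of $s$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t1.2}]
Put $s_0=2d+1$ or $s_0=3d$, according to the alternative that holds in
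\eqref{1.1}. Consider the forms $F(A{\mathbf y})$, with $A$ an $s\times s_0$
matrix. By Bertini's theorem, they are non-singular for $A$ in a non-empty
Zariski open set. Write $F=\sum\alpha_iP_i$, where the $\alpha_i\in\dbK_\infty$
and the $P_i\in\dbK[\bfx]$ are each linearly independent over $\dbK$. There are
at least two terms, and $P_1(A{\mathbf y})$ and $P_2(A{\mathbf y})$ remain
independent on a non-empty Zariski open set. Also, by Hensel's lemma, the form
$F(A{\mathbf y})$ has a non-singular zero over $\dbK_\infty$ for all $A$ in some
non-empty set that is open in the topology of $\dbK_\infty$.

We may thus choose $A$ over $\dbK$, and after scaling over $\dbF_q[t]$, so that
$F(A{\mathbf y})$ is non-singular, irrational and isotropic. Now apply Theorem
\ref{t1.3}(a) to this form with $M=\lfloor\nu e\rfloor$. The conclusion follows
with $\nu/2$ in place of $\nu$.
\end{proof}

\section{Smaller characteristic}\label{s7}
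It remains to prove the last assertion of Theorem \ref{t3.1}. We return to the
notation of \S\ref{s3}, with $s\ge 3d$ and with characteristic exceeding $d$. We
degenerate curves to chains of lines, in the spirit of \cite{HRS}, by means of
quadratic weights like those of \cite{HL}.

Write $\nabla F(x+zy)=\sum_{i=0}^Dg_i(x,y)z^i$, and let $P(x,y)$ be the span of
$g_0,\ldots,g_D$. Put $\Gamma_x=\{y:F(x+zy)=0\}$. Call a pair $(x,y)$ with
$y\in\Gamma_x$ {\it free} when $\dim P(x,y)=d$. This condition is symmetric in
$x$ and $y$. It implies that $\Gamma_x$ is smooth of dimension $r$ at $y$, with
conormal space $P(x,y)$.

For each $\tet\in\dbP^D$, the cone $\sum\tet_ig_i(x,y)=0$ meets the subspace
$y=\lam x$ only at $0$, provided that $\sum\tet_i\binom Di\lam^i\ne 0$. This
cone therefore has dimension at most $s$. On letting $\tet$ vary, we find that
\begin{equation}\label{7.1}
\text{the non-free pairs have dimension at most }s+d-1\le 2r-1.
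\end{equation}

Let $S\subseteq X_L$ be a cone. Enlarge the field of constants to an
algebraically closed extension of infinite transcendence degree, and form
$\Omega$ as before. Write the points of $S(\Omega)$ as
$y=\sum_{i<L}\rho^{i(i-1)/2}y_iz^i$. The reduction of $S$ in the coordinates
$y_i$ is defined over $k$. We may therefore choose $y$ so that the $y_i$ are
integral, and their reductions $x_0,\ldots,x_{L-1}$ have transcendence degree
$\dim S$ over $k$. Since $\rho^{i(i+1)/2}y(\rho^{-i}z)$ reduces to
$z^i(x_i+zx_{i+1})$, we have $x_{i+1}\in\Gamma_{x_i}$.

Let $a_i$ and $b_i$ be the transcendence degrees over $k$ of $x_i$ and of
$(x_i,x_{i+1})$. Let $f_i\le b_i-a_i$ be that of $x_{i+1}$ over
$k(x_0,\ldots,x_i)$. For $0\le i\le L-2$, put
$$\gamma_i=r-f_i-\tfrac12(a_i-a_{i+1})\ge r-b_i+\tfrac12(a_i+a_{i+1}).$$
If $(x_i,x_{i+1})$ is not free, then \eqref{7.1} gives
$\gamma_i\ge r-\frac12b_i\ge\frac12$. If it is free, then
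$b_i\le r+\min\{a_i,a_{i+1}\}$. Thus $\gamma_i\ge 0$, with equality only when
$a_i=a_{i+1}$ and $f_i=r$. Call $i$ {\it good} when $\gamma_i=0$, and let $n_0$
be the number of indices that are not good. Since $\dim S=a_0+\sum f_i$, we
obtain on summing the bound
\begin{equation}\label{7.2}
\dim S\le r(L-1)+s-\tfrac12n_0.
\end{equation}

\begin{lemma}\label{l7.1}
If $i$ is good, then $x_i$ is a generic point of $X$ over $k$. If $i-1$ is also
good, then $P(x_{i-1},x_i)\cap P(x_i,x_{i+1})$ has dimension one.
\end{lemma}

\begin{proof}
Put $x=x_i$. Over $k(x_0,\ldots,x_i)$, the point $x_{i+1}$ is generic in an
$r$-dimensional component $\Gamma$ of $\Gamma_x$. This component is a cone
stable under translation by $x$, and so contains $x$. The closure $Y$ of
$x_{i+1}$ over $k$ contains $\Gamma$, and has dimension $a_{i+1}=a_i$. Hence $x$
is a generic point of $Y$, and $\Gamma\subseteq T_xY$. If $a_i=r$, then $\Gamma$
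is a linear subspace of $X$ of dimension exceeding $s/2$, which is impossible
for non-singular $F$. Thus $a_i>r$, and by \eqref{7.1} the non-free points of
$\Gamma$ have dimension at most $r-2$. It follows that $\Gamma$ contains a cone
of dimension $2$ whose non-zero points are all free.

If $Y\ne X$, then some covector $u$ independent of $g_0=\nabla F(x)$ annihilates
$T_xY$, and hence $\Gamma$. It therefore lies in $P(x,y)$ for every free
$y\in\Gamma$. This contradicts Lemma \ref{l2.1}, applied to $g_1,\ldots,g_D$
modulo $g_0$. Thus $Y=X$.

The non-free points of $\Gamma$ now have dimension at most $d\le r-d$. Hence
$\Gamma$ contains a cone $\Gamma'$ of dimension $d$ whose non-zero points are
all free. Put $P'=P(x_{i-1},x)$. If the second assertion fails, then by
specialisation $P(x,y)\cap P'$ is non-zero modulo $g_0$ for every non-zero
$y\in\Gamma'$. The closed set of pairs
$([y],[u])\in\dbP\Gamma'\times\dbP(P'/g_0)$ with $u\in P(x,y)$ then has
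dimension at least $d-1$. Since $\dbP(P'/g_0)$ has dimension $d-2$, some fibre
has positive dimension. This again contradicts Lemma \ref{l2.1}.
\end{proof}

\begin{lemma}\label{l7.2}
Let $(x,y)$ be free, and let $\omega$ be a non-zero polynomial bivector with
$\omega\wedge\nabla F(x+zy)=0$. Then $\deg\omega\ge D-1$, and in the case of
equality the coefficients of $\omega$ lie in $\bigwedge^2P(x,y)$.
\end{lemma}

\begin{proof}
Extend $g_0,\ldots,g_D$ to a basis, so that
$\nabla F=(1,z,\ldots,z^D,0,\ldots,0)$. When $l>D$, the relation gives
$\omega_{il}=z^i\omega_{0l}$ for $i\le D$, and $\omega_{il}=0$ for $i>D$. All
these entries vanish when $\deg\omega<D$. For $i,l\le D$ one has
$\omega_{il}=z^i\omega_{0l}-z^l\omega_{0i}$. Suppose that $\deg\omega<D-1$. On
taking $l=D$ and examining the coefficient of $z^{D-1}$ for $0<i<D$, we find
that $\omega_{0D}=0$. It follows that every $\omega_{0i}$ vanishes, and hence
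that $\omega=0$.
\end{proof}

We may now complete the proof of Theorem \ref{t3.1}. The bound for $X_L$ is
contained in \eqref{7.2}. When $S$ is cut out in $X_L$ by a fixed non-zero
$G\in\calG$, Lemma \ref{l7.1} shows that no index is good. On applying
\eqref{7.2} and letting $G$ vary, we dispose of the third map in \eqref{3.1}.

Suppose instead that $S$ is the locus on which the first or second map is not
injective, and let $f\ne 0$ lie in the kernel at $y$. Normalise $f(\rho^{-i}z)$
to have norm $1$, and let $\alpha_i$ and $\alpha_i'$ be the lowest and highest
degrees occurring in its reduction. This reduction has vanishing wedge product
with $\nabla F(x_i+zx_{i+1})$. Moreover, the Newton polygon of $f$ shows that
$\alpha_{i-1}'\le\alpha_i$, and that in the case of equality the two
corresponding coefficients are proportional.

For the first map, each good $i$ satisfies $\alpha_i'-\alpha_i\ge D$. Hence
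$$D(L-1-n_0)\le(D-\del)L.$$
For the second, suppose that $i-1$ and $i$ are both good. By Lemma \ref{l7.1},
the spaces $\bigwedge^2P(x_{i-1},x_i)$ and $\bigwedge^2P(x_i,x_{i+1})$ meet only
at $0$. Lemma \ref{l7.2} therefore gives $\alpha_i'-\alpha_{i-1}\ge 2D-1$. On
summing over disjoint pairs of consecutive indices, we obtain
$$(2D-1)(\tfrac12L-1-n_0)\le(D-1+\kappa)L.$$
In either case $n_0\ge\del L/D-1$, and \eqref{7.2} yields
$\dim S\le(r-\beta)L+s$. This completes the proof of Theorem \ref{t3.1}.

\begin{thebibliography}{99}

\bibitem{BR}
R. Beheshti and E. Riedl, \emph{Linear subspaces of hypersurfaces}, Duke Math.
J. \textbf{170} (2021), 2263--2288.

\bibitem{Bom}
E. Bombieri, \emph{On exponential sums in finite fields, II}, Invent. Math.
\textbf{47} (1978), 29--39.

\bibitem{DH}
H. Davenport and H. Heilbronn, \emph{On indefinite quadratic forms in five
variables}, J. London Math. Soc. \textbf{21} (1946), 185--193.

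\bibitem{Del}
P. Deligne, \emph{La conjecture de Weil, I}, Publ. Math. IH\'ES \textbf{43}
(1974), 273--307.

\bibitem{GL}
S. R. Ghorpade and G. Lachaud, \emph{\'Etale cohomology, Lefschetz theorems and
number of points of singular varieties over finite fields}, Mosc. Math. J.
\textbf{2} (2002), 589--631.

\bibitem{HRS}
J. Harris, M. Roth and J. Starr, \emph{Rational curves on hypersurfaces of low
degree}, J. Reine Angew. Math. \textbf{571} (2004), 73--106.

\bibitem{HL}
M. Hase-Liu, \emph{Birch's theorem over function fields with quadratically many
variables}, arXiv:2608.27285.

\bibitem{Hoo}
C. Hooley, \emph{On the number of points on a complete intersection over a
finite field}, with an appendix by N. M. Katz, J. Number Theory \textbf{38}
(1991), 338--358.

\bibitem{Kol}
J. Koll\'ar, \emph{Rational curves on algebraic varieties}, Springer, Berlin,
1996.

\bibitem{Laz}
R. Lazarsfeld, \emph{Positivity in algebraic geometry, I}, Springer, Berlin,
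2004.

\bibitem{Lee}
S. A. Lee, \emph{Birch's theorem in function fields}, arXiv:1109.4953.

\bibitem{LT}
B. Lehmann and S. Tanimoto, \emph{Geometric Manin's conjecture and rational
curves}, Compos. Math. \textbf{155} (2019), 833--862.

\bibitem{MS}
D. Maclagan and B. Sturmfels, \emph{Introduction to tropical geometry}, Amer.
Math. Soc., Providence, RI, 2015.

\bibitem{Mar}
G. A. Margulis, \emph{Formes quadratiques ind\'efinies et flots unipotents sur
les espaces homog\`enes}, C. R. Acad. Sci. Paris S\'er. I Math. \textbf{304}
(1987), 249--253.

\bibitem{Moh}
A. Mohammadi, \emph{Unipotent flows and isotropic quadratic forms in positive
characteristic}, Int. Math. Res. Not. (2011), 4535--4554.

\bibitem{Pug}
T. Pugin, \emph{An algebraic circle method}, Ph.D. thesis, Columbia University,
2011.

\bibitem{Saw}
W. Sawin, \emph{The asymptotic in Waring's problem over function fields via a
singular locus in the circle method}, arXiv:2412.14053.

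\bibitem{Sch}
W. M. Schmidt, \emph{Diophantine inequalities for forms of odd degree}, Adv. in
Math. \textbf{38} (1980), 128--151.

\bibitem{Spe}
C. V. Spencer, \emph{Diophantine inequalities in function fields}, Bull. London
Math. Soc. \textbf{41} (2009), 341--353.

\bibitem{SW}
C. V. Spencer and T. D. Wooley, \emph{Diophantine inequalities and
quasi-algebraically closed fields}, Israel J. Math. \textbf{191} (2012),
721--738; arXiv:1004.3245.

\bibitem{Tia}
Z. Tian, \emph{Hasse principle for three classes of varieties over global
function fields}, Duke Math. J. \textbf{166} (2017), 3349--3424.

\bibitem{Yu}
C. Yu, \emph{Dimensions of Fano schemes of lines on hypersurfaces},
arXiv:2610.38812.

\end{thebibliography}
\end{document}
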